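\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\pihalf}{\frac{\pi}{2}}
\newcommand{\Si}{\Sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Center Conjecture in type $H_4$ and convex subsets of
three-dimensional spherical buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Tits' Center Conjecture for spherical buildings of type $H_4$, the
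one type left open by earlier work. The conjecture therefore holds for all
spherical buildings, thick or not. We deduce this from the strong form of the
conjecture in dimension three: a closed convex subset of a three-dimensional
spherical building, which need not be a subcomplex, is a subbuilding or
contains a point fixed by its stabilizer. The main tool is a variational
argument, valid in all dimensions, which finds whole faces of the building
inside a top-dimensional convex subset of circumradius $>\pihalf$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the following fixed point problem.

\begin{question}\label{ques:main}
Let $C$ be a closed convex subset of a spherical building $B$, and suppose
that $C$ is not a subbuilding. Is there a point of $C$ fixed by all isometries
of $B$ which preserve $C$?
\end{question}

For convex subcomplexes, and for automorphisms of the polyhedral structure, a
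positive answer is Tits' Center Conjecture. The statement for arbitrary closed
convex subsets is known as the strong Center Conjecture. It is motivated by
geometric invariant theory, see \cite{BMR:strong,BMR:edifices}, and by the
study of convex sets in symmetric spaces, see \cite{KL:convex,BL:centers}.

The Center Conjecture was proved by M\"uhlherr and Tits \cite{MT} for the
classical types, by Leeb and Ramos-Cuevas \cite{LRC} for $F_4$ and $E_6$, and by
Ramos-Cuevas \cite{RC:center} for $E_7$ and $E_8$. A uniform proof for
top-dimensional subcomplexes of thick buildings is due to M\"uhlherr and Weiss
\cite{MW}. Balser and Lytchak \cite{BL:centers} answered
Question~\ref{ques:main} for all convex subsets of dimension at most two, which
includes the type $H_3$. The outcome, recorded in the introduction of
\cite{RC:center}, is that the Center Conjecture holds for all spherical
buildings without factors of type $H_4$.

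There are no thick buildings of type $H_4$, but the remaining case does not
reduce to the thick ones. For instance, the Weyl groups of types $A_4$ and
$D_4$ are reflection subgroups of the one of type $H_4$. Any thick building of
type $A_4$ or $D_4$ can therefore be subdivided into a building of type $H_4$,
and a convex subcomplex of the subdivision is usually not a subcomplex of the
building we started with. Our first result settles this case.

\begin{theoremi}\label{thmi:H4}
Let $B$ be a spherical building of type $H_4$ and let $K\subset B$ be a convex
subcomplex. Then $K$ is a subbuilding, or the automorphisms of $B$ preserving
$K$ have a common fixed point in $K$.
\end{theoremi}

\begin{corollaryi}\label{cori:all}
The Center Conjecture holds for all spherical buildings, thick or not.
\end{corollaryi}

We do not use the subdivision at all. Instead we prove the strong conjecture
for buildings of the first dimension not covered by \cite{BL:centers}.

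\begin{theoremi}\label{thmi:dim3}
Let $B$ be a spherical building of dimension three and let $C\subset B$ be a
closed convex subset. Then $C$ is a subbuilding, or the isometries of $B$
preserving $C$ have a common fixed point in $C$.
\end{theoremi}

For top-dimensional subsets only the dimensions of the factors matter.

\begin{theoremi}\label{thmi:factors}
The conclusion of Theorem~\ref{thmi:dim3} holds for top-dimensional closed
convex subsets of any spherical building whose irreducible factors have
dimension at most three.
\end{theoremi}

In general, Question~\ref{ques:main} remains open in dimension four and higher.

The proofs for subcomplexes use constantly that a subcomplex contains the face
spanned by any of its points. A general convex subset need not contain a single
vertex. The next theorem, which has no restriction on the dimension, replaces
this missing property. Note that sets of circumradius $\leq\pihalf$ always have
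a fixed point, by \cite{BL:centers}.

\begin{theoremi}\label{thmi:faces}
Let $B$ be a spherical building of dimension at least two whose chambers are
simplices. Let $C\subset B$ be a top-dimensional closed convex subset of
circumradius $>\pihalf$ which is not a subbuilding. Then $C$ contains a
two-dimensional face of $B$. It also contains a vertex of $B$ which has no
antipode in $C$.
\end{theoremi}

The idea comes from the work of Ramos-Cuevas \cite{RC:subcomplexes} on the
question of Kleiner and Leeb \cite[Question 1.5]{KL:convex}, which asks whether
a convex subset must be a subbuilding or have circumradius $\leq\pihalf$. There,
centers are obtained as unique minima of \emph{nicely convex} functions. In each
apartment these functions are maxima of weighted functions $-\cos d(\cdot,x)$,
and their minima are called \emph{weighted incenters}. We neither assume nor
prove the radius bound, but we use the same kind of functions twice.

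First, we vary the weights in a sum of such functions until it is about to take
negative values. We show that each of its zeros is then the unique minimum of a
suitable perturbation, and hence lies in $C$. The zeros form a subcomplex of
$B$, and this leads to Theorem~\ref{thmi:faces}. Second, we consider the points
of root type in $C$ which have no antipode in $C$. We show that they determine a
weighted incenter, which is the required fixed point
(Proposition~\ref{prop:roots}). In dimension three, Theorem~\ref{thmi:faces}
supplies enough vertices to conclude.

Some further ideas are borrowed. Semistability of weighted configurations is
due to Kapovich, Leeb and Millson \cite{KLM}. Minimizing a norm over a convex
set of directions goes back to Kempf \cite{Kempf} and was applied to the strong
conjecture in \cite{BMR:strong}. Vertices without antipodes play a central role
in \cite{LRC,RC:center}, and root geometry does so in \cite{MW}. The induction
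in Proposition~\ref{prop:roots} imitates the proof of Jacobson's theorem on
weakly closed sets of nilpotent operators \cite[Chapter II]{Jacobson}.

\tableofcontents

\section{Preliminaries}

We regard spherical buildings as CAT(1) spaces modelled on a spherical Coxeter
complex $(S,W)$, and refer to \cite[Section 3]{KL:quasi} for their basic
properties and to \cite{BH} for metric geometry. Buildings are not assumed to be
thick. We call $W$ \emph{essential} if it has no fixed point in $S$; this means
that the chambers are simplices. Every building has a canonical thick structure,
which is preserved by all isometries. With this structure it is the join of a
(possibly empty) sphere and of irreducible thick buildings, its
\emph{irreducible factors}.

\subsection{The cone over a building}

Let $B$ be a spherical building of dimension $n-1$ and let $V$ be the Euclidean
cone over $B$. It is a complete CAT(0) space. We call its elements
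\emph{vectors}, write $0$ for the apex and $|x|$ for the distance from $0$ to
$x$, and identify points of $B$ with rays in $V$. The words apartment, chamber
and face are also used for the corresponding cones. Apartments are thus
Euclidean spaces of dimension $n$.

Two vectors $x,y$ lie in a common apartment, where we can form $\ip xy$ and
$x+y$. Neither depends on the apartment: $\ip xy$ is $|x||y|$ times the cosine
of the distance in $B$, and $x+y$ is twice the midpoint of $x$ and $y$. The
addition is not associative.

\begin{lemma}\label{lem:concave}
For $z\in V$ the function $\ip{\cdot}{z}$ is concave, that is,
\begin{equation}\label{eq:concave}
\ip{x+y}{z}\geq \ip xz+\ip yz .
\end{equation}
It is linear on each chamber. After identifying the chambers with the model
chamber, only finitely many linear forms occur.
\end{lemma}

\begin{proof}
Let $m$ be the midpoint of $x$ and $y$. The CAT(0) inequality gives
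\[
d(m,z)^2\leq \tfrac12 d(x,z)^2+\tfrac12 d(y,z)^2-\tfrac14 d(x,y)^2 ,
\]
and for $z=0$ equality holds. Subtracting the two relations
gives~\eqref{eq:concave}. Any chamber lies in an apartment together with $z$.
The resulting linear forms on the model chamber belong to one $W$-orbit.
\end{proof}

On $B$, inequality~\eqref{eq:concave} says that $f=-\cos d(\cdot,z)$ satisfies
\[
f(x)+f(y)\geq 2\cos\bigl(\tfrac{d(x,y)}2\bigr)f(m),
\]
where $m$ is now the midpoint in $B$. This is the inequality in the definition
of nicely convex functions \cite[Section 2.3.1]{RC:subcomplexes}. We work with
the negatives of such functions, extended homogeneously to $V$.

\subsection{Retractions and links}\label{sec:links}

Let $\sigma$ be a chamber in an apartment $A$. The retraction $\rho:V\to A$
centered at $\sigma$ is $1$-Lipschitz and homogeneous, fixes $A$, and preserves
norms and types. It satisfies
\begin{equation}\label{eq:retraction}
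\ip xy=\ip{\rho(x)}{y}\qquad\text{for } x\in V,\ y\in\sigma .
\end{equation}

Suppose that $W$ is essential and let $\tau$ be a face; we allow $\tau=\{0\}$.
The tangent cone of $V$ at an interior point of $\tau$ is a product
$E_\tau\times V_\tau$. Here $E_\tau$ is the vector space spanned by $\tau$ and
$V_\tau$ is the cone over the link $\Si_\tau B$, whose Weyl group is again
essential. There is a natural map
\[
(\pi_\tau,\lambda_\tau):V\to E_\tau\times V_\tau
\]
which takes each apartment containing $\tau$ linearly and isometrically onto an
apartment. If $z$ lies in a chamber containing $\tau$, then for all $x\in V$
\begin{equation}\label{eq:link}
\ip zx=\ip{\pi_\tau(z)}{\pi_\tau(x)}+\ip{\lambda_\tau(z)}{\lambda_\tau(x)} ,
\end{equation}
because some apartment contains this chamber and $x$. The union of the chambers
containing $\tau$ is the \emph{star} of $\tau$. It is a neighborhood of every
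interior point of $\tau$.

\subsection{Convex subsets}

A subset of $B$ is \emph{convex} if it contains the segment between any two of
its points at distance $<\pi$. Throughout, $C$ denotes a non-empty closed convex
subset of $B$ and also its cone in $V$. This cone is closed, convex and stable
under addition. We call $C$ \emph{top-dimensional} if it contains a non-empty
open subset of a chamber; otherwise $\dim C<\dim B$. It is a \emph{subbuilding}
if any two of its points lie in a round sphere $s\subset C$ with
$\dim s=\dim C$. We use the following results of Balser and Lytchak.

\begin{theorem}\label{thm:BL}
\begin{enumerate}[(i)]
\item \cite[Theorem 1.1]{BL:like} The set $C$ is a subbuilding if and only if
it contains a round sphere of dimension $\dim C$, and also if and only if each
of its points has an antipode in $C$.
\item \cite[Proposition 1.4]{BL:centers} If $C$ has circumradius $\leq\pihalf$,
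then some point of $C$ is fixed by all isometries of $C$.
\item \cite[Theorem 1.1]{BL:centers} If $\dim C\leq2$ and $C$ is not a
subbuilding, then some point of $C$ is fixed by all isometries of $C$.
\end{enumerate}
\end{theorem}

We call $C$ \emph{large} if no non-zero $x\in C$ satisfies $\ip xc\geq0$ for all
$c\in C$. Sets of circumradius $>\pihalf$ are large. Sets which are not large
are covered by Theorem~\ref{thm:BL}(ii).

\begin{lemma}\label{lem:projection}
The nearest point projection $p:V\to C$ satisfies $|p(x)|\leq|x|$ and
$\ip{p(x)}c\geq\ip xc$ for all $x\in V$ and $c\in C$.
\end{lemma}

\begin{proof}
Since $p$ is $1$-Lipschitz and fixes $tc$, we have
$|p(x)|^2-2t\ip{p(x)}c\leq|x|^2-2t\ip xc$ for all $t\geq0$. Take $t=0$ and
$t\to\infty$.
\end{proof}

\subsection{Unopposed points}

A non-zero vector of $C$ is \emph{unopposed} if it has no antipode in $C$.

Recall that if $u,\hat u\in B$ are antipodal, then each direction at $u$ is the
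initial direction of a unique segment from $u$ to $\hat u$. The union of these
segments is closed, convex and isometric to the suspension of $\Si_uB$. Two
segments with the same initial direction have a common initial piece. So if
$u,\hat u\in C$, and if some segment in $C$ starts at $u$ in the direction $v$,
then the segment from $u$ to $\hat u$ with direction $v$ lies in $C$.

\begin{lemma}\label{lem:ideal}
If $x\in C$ is unopposed and $y\in C$, then $x+y$ is non-zero and unopposed.
\end{lemma}

\begin{proof}
We may assume that $y$ is not a multiple of $x$. As a point of $B$, the sum
$m=x+y$ is then interior to the segment $xy$. Suppose that $m$ has an antipode
$\hat m\in C$. Go from $x$ to $m$, and continue along the segment from $m$ to
$\hat m$ which starts towards $y$. This is a local geodesic in $C$ of length
$>\pi$. Local geodesics of length $\pi$ in a CAT(1) space are segments, so we
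pass through an antipode of $x$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:equator}
Let $n\geq2$. Suppose that $C$ is top-dimensional, is not a subbuilding, and
contains antipodal points $u,\hat u$. Let $L\subset\Si_uB$ be the set of initial
directions of segments in $C$.
\begin{enumerate}[(i)]
\item The set $L$ is closed, convex and top-dimensional, and it is not a
subbuilding. It is isometric to the convex set
$\{y\in C : d(u,y)=d(\hat u,y)=\pihalf\}$.
\item If $v$ is unopposed in $L$, then all interior points of the segment from
$u$ to $\hat u$ with direction $v$ are unopposed in $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $C$ meets the suspension of $\Si_uB$ exactly in the suspension of
$L$. This gives the isometry and shows that $L$ is closed and convex. Some
apartment through $u$ meets $C$ in a top-dimensional convex set, so $L$ is
top-dimensional. If $L$ were a subbuilding, then $C$ would contain a
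top-dimensional sphere, contrary to Theorem~\ref{thm:BL}(i).

(ii) Let $z\neq u$ be a point of the segment so close to $u$ that $u$ and $z$
lie in a common chamber. Suppose that $\hat z\in C$ is antipodal to $z$. In an
apartment containing this chamber and $\hat z$, the point $u$ lies on a segment
from $z$ to $\hat z$. The direction of $u\hat z$ is then an antipode of $v$ in
$L$, which is impossible. So $z$ is unopposed. The other interior points have
the form $z+tu$ or $z+t\hat u$ with $t>0$, and Lemma~\ref{lem:ideal} applies.
\end{proof}

\section{Faces contained in convex subsets}\label{sec:faces}

In this section $C$ is top-dimensional. A \emph{configuration} is a finite
family $\mu=(c_1,\dots,c_k)$ of vectors of $C$. We think of their norms as
weights and put
\[
f_\mu=\sum_{i=1}^k\ip{\cdot}{c_i}.
\]
This function is concave on $V$ and linear on chambers. Following \cite{KLM},
we call $\mu$ \emph{semistable} if $f_\mu\leq0$ on $V$. We call $\mu$
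\emph{full} if it includes $n$ linearly independent vectors lying in one
chamber. A subset of $V$ is \emph{balanced} if $f_\mu$ vanishes on it for some
full semistable $\mu$.

\subsection{Semistable configurations}

\begin{lemma}\label{lem:exists}
If $C$ is large, then there is a full semistable configuration.
\end{lemma}

\begin{proof}
Choose linearly independent $b_1,\dots,b_n\in C$ in one chamber, and let $b$ be
their sum. By \eqref{eq:retraction} there is $\delta>0$ such that
$\ip xb\geq\delta|x|$ whenever $\ip x{b_j}\geq0$ for all $j$. For finite sets
$F\subset C$ containing the $b_j$, consider
\[
D_F=\{x\in V : |x|\leq1,\ \ip xb\geq\delta,\ \ip xc\geq0
\text{ for all } c\in F\}.
\]
These sets are closed, bounded and convex, and they decrease as $F$ grows.
Suppose that none of them is empty. Since $V$ is a complete CAT(0) space, their
elements of least norm form a Cauchy net, whose limit $x$ lies in all of them.
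By Lemma~\ref{lem:projection}, $p(x)\neq0$ and $\ip{p(x)}c\geq0$ for all
$c\in C$. This contradicts largeness.

So $D_F=\emptyset$ for some $F$. By the choice of $\delta$, the only vector $x$
with $\ip xc\geq0$ for all $c\in F$ is $x=0$. Let
\[
Q=\{t\in\R^F : \text{there is } x\in V \text{ with } t_c\leq\ip xc
\text{ for all } c\in F\}.
\]
By Lemma~\ref{lem:concave}, $Q$ is a convex cone and a finite union of
polyhedral cones, hence closed. It is disjoint from the standard simplex of
$\R^F$. Separating the two sets, we find weights $m_c>0$ with
$\sum_c m_ct_c\leq0$ on $Q$. The configuration $(m_cc)_{c\in F}$ is full and
semistable.
\end{proof}

The next lemma is the key step. A priori the zeros of $f_\mu$ are only known to
lie in $V$.

\begin{lemma}\label{lem:balanced}
Every balanced subset of $V$ is contained in $C$.
\end{lemma}

\begin{proof}
Let $\mu$ be full and semistable, and let $f_\mu(x)=0$. Let $b_1,\dots,b_n$ be
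linearly independent members of $\mu$ in a chamber $\sigma$. Let $\rho$ be a
retraction centered at $\sigma$, and write $\rho(x)=\sum_j s_jb_j$ with
$s_j\in\R$. Choose $\varepsilon>0$ so small that $1+\varepsilon s_j>0$ for all
$j$. Replacing each $b_j$ by $(1+\varepsilon s_j)b_j$ gives a new configuration
$\nu$. By \eqref{eq:retraction},
\[
f_\nu(y)=f_\mu(y)+\varepsilon\ip{\rho(y)}{\rho(x)} .
\]
Since $\rho$ preserves norms, the function
$h(y)=f_\nu(y)-\frac\varepsilon2|y|^2$ satisfies
\[
h(y)=f_\mu(y)+\tfrac\varepsilon2|x|^2-\tfrac\varepsilon2|\rho(y)-\rho(x)|^2
\leq\tfrac\varepsilon2|x|^2=h(x).
\]
Now $h$ is strictly concave, so $x$ is its only maximum point. By
Lemma~\ref{lem:projection} we have $h(p(x))\geq h(x)$. Hence $x=p(x)\in C$.
\end{proof}

\subsection{Balanced faces}

\begin{proposition}\label{prop:triangle}
Suppose that $W$ is essential and $C$ is large. Then there is a balanced face
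with $\min(3,n)$ vertices.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:exists} the face $\{0\}$ is balanced. Let $\tau$ be a balanced
face with the largest possible number $d$ of vertices, and let $\mu$ be a full
semistable configuration with $f_\mu=0$ on $\tau$. Assume that $d\leq2$ and
$d<n$. We write $\pi,\lambda$ for the maps $\pi_\tau,\lambda_\tau$ of
Section~\ref{sec:links}. By \eqref{eq:link}, $f_\nu$ vanishes on $\tau$ if and
only if $\sum_{c\in\nu}\pi(c)=0$.

\emph{Step 1. Every configuration $\nu$ with $\sum_{c\in\nu}\pi(c)=0$ is
semistable.}
Let $\mathcal V$ be the set of vertices of the star of $\tau$ which are not in
$\tau$, taken with norm $1$. Consider a configuration whose function vanishes on
$\tau$ and is $\leq0$ on $\mathcal V$. This function is $\leq0$ on the star, so
it has a local maximum at an interior point of $\tau$. By concavity the
configuration is semistable.

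By the maximality of $d$, we have $f_\mu<0$ on $\mathcal V$. If $\nu$ is not
semistable, then $f_\nu(v)>0$ for some $v\in\mathcal V$. Both functions take only
finitely many values on $\mathcal V$ (Lemma~\ref{lem:concave}). So there is
$t>0$ such that $f_\mu+tf_\nu$ is $\leq0$ on $\mathcal V$ and vanishes at some
$v\in\mathcal V$. The union of $\mu$ and $t\nu$ is then full and semistable, and
it balances the face spanned by $\tau$ and $v$. This contradicts the maximality
of $d$.

\emph{Step 2. Let $\nu$ be as in Step 1. If $\lambda$ vanishes on all its members
except possibly $c$ and $c'$, then $|\lambda(c)|=|\lambda(c')|$. In particular,
$\lambda$ cannot be non-zero on exactly one member.}
Apply \eqref{eq:link} near an interior point of $\tau$. Semistability gives
$\ip z{\lambda(c)}+\ip z{\lambda(c')}\leq0$ for all $z\in V_\tau$. Taking
$z=\lambda(c)$ yields $|\lambda(c)|\leq|\lambda(c')|$, and the reverse inequality
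follows by symmetry.

\emph{Step 3. The contradiction.}
Let $b\in C$ be an interior point of a chamber. Since $d<n$, we have
$\lambda(b)\neq0$. If $d=0$, then $\nu=(b)$ contradicts Step~2. So let
$d\in\{1,2\}$.

The vectors $\pi(c)$, $c\in\mu$, have sum zero, and they span $E_\tau$ because
$\mu$ is full. Hence every vector of $E_\tau$ is a non-negative combination of
them. Choose an interior point $x$ of $\tau$ which is not in the span of fewer
than $d$ of them. By Carath\'eodory's theorem there are $c_1,\dots,c_d\in\mu$
such that the $\pi(c_i)$ form a basis of $E_\tau$ and $-x$ has positive
coordinates in this basis. For $y$ in a neighborhood $O\subset\tau$ of $x$ in
$E_\tau$ we can therefore write
\[
-y=\sum_{i=1}^d a_i(y)\,\pi(c_i),\qquad a_i(y)>0,
\]
where the $a_i$ are linearly independent linear forms.

By Lemma~\ref{lem:balanced} we have $O\subset C$, and $\lambda=0$ on $O$. Apply
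Step~2 to the configuration $(y,a_1(y)c_1,\dots,a_d(y)c_d)$. For $d=1$ we get
$\lambda(c_1)=0$. For $d=2$ we get $a_1(y)|\lambda(c_1)|=a_2(y)|\lambda(c_2)|$ for
all $y\in O$, so $\lambda(c_1)=\lambda(c_2)=0$.

Finally let $x'=x+\varepsilon b\in C$, with $\varepsilon>0$ so small that
$y=\pi(x')$ lies in $O$. Then $\lambda(x')=\varepsilon\lambda(b)\neq0$, and the
configuration $(x',a_1(y)c_1,\dots,a_d(y)c_d)$ contradicts Step~2.
\end{proof}

\subsection{Unopposed vertices}

\begin{proposition}\label{prop:unopposed}
Suppose that $W$ is essential, and that $C$ is large and not a subbuilding.
\begin{enumerate}[(i)]
\item Let $u$ be a balanced vertex. Then $u$ is unopposed, or there is a segment
of length $\pi$ in $C$ which starts at $u$ along an edge of $B$ and all of whose
interior points are unopposed.
\item The set $C$ contains an unopposed vertex.
\end{enumerate}
\end{proposition}

\begin{proof}
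We use induction on $n$. For $n=1$, a convex subset which is not a subbuilding
is a single point and is not large, so there is nothing to prove. Let $n\geq2$.

(i) We have $u\in C$ by Lemma~\ref{lem:balanced}. Suppose that $u$ has an
antipode $\hat u\in C$, and let $L\subset\Si_uB$ be as in
Lemma~\ref{lem:equator}. The cone over $L$ contains $\lambda_u(C)$.

We claim that $L$ is large. Let $\mu$ be full and semistable with $f_\mu(u)=0$.
By \eqref{eq:link},
\[
\sum_{c\in\mu}\ip z{\lambda_u(c)}\leq0\qquad\text{for all } z\in V_u .
\]
If $z$ has non-negative scalar product with every vector of $L$, then all terms
of this sum vanish. Since $\mu$ is full, some of the $\lambda_u(c)$ lie in one
chamber of $V_u$ and span an apartment containing it. Now \eqref{eq:retraction},
applied in $V_u$, gives $z=0$. This proves the claim.

By Lemma~\ref{lem:equator}(i) and the induction hypothesis, $L$ contains a vertex
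$v$ which is unopposed in $L$. The segment from $u$ to $\hat u$ with direction
$v$ starts along an edge, and Lemma~\ref{lem:equator}(ii) applies to it.

(ii) By Proposition~\ref{prop:triangle} there is a balanced vertex $u$. By (i),
either $u$ is unopposed or the other end of the edge is.
\end{proof}

Theorem~\ref{thmi:faces} follows from Lemma~\ref{lem:balanced} and
Propositions~\ref{prop:triangle} and~\ref{prop:unopposed}.

\section{Reducing to the irreducible case}

From now on, $\Gamma$ denotes the group of isometries of $B$ preserving $C$.

\begin{proposition}\label{prop:reduction}
Suppose that $C$ is top-dimensional, large and not a subbuilding. Then there is
an irreducible factor $B_1$ of $B$ such that $C\cap B_1$ is non-empty and not a
subbuilding. If the stabilizer of $B_1$ in $\Gamma$ fixes a point of
$C\cap B_1$, then $\Gamma$ fixes a point of $C$.
\end{proposition}

\begin{proof}
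We use the thick structure. Write $V=\R^k\times V'$, where $V'$ is the cone over
the join of the irreducible factors. Let $\mu$ be a full semistable
configuration. The function $f_\mu$ is linear and $\leq0$ on $\R^k$, so it
vanishes there. By Lemma~\ref{lem:balanced} we have $\R^k\subset C$. Hence
$C=\R^k\times C'$ with $C'=C\cap V'$.

Since $C$ is not a subbuilding, $V'\neq\{0\}$. The set $C'$ is top-dimensional in
$V'$, large and not a subbuilding. By Proposition~\ref{prop:unopposed} it
contains an unopposed vertex. This vertex lies in an irreducible factor $B_1$,
and $C\cap B_1$ is not a subbuilding by Theorem~\ref{thm:BL}(i).

Let $x\in C\cap B_1$ be fixed by the stabilizer of $B_1$. The group $\Gamma$
permutes the irreducible factors, and the orbit $\Gamma x$ has at most one point
in each of them. So the orbit consists of pairwise orthogonal vectors in one
apartment. Their sum is a non-zero vector of $C$ fixed by $\Gamma$.
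\end{proof}

The following observation takes care of isometries which do not preserve types.

\begin{lemma}\label{lem:index2}
Let $\dim B=3$, and suppose that $C$ is top-dimensional and not a subbuilding.
If a subgroup of index at most two in $\Gamma$ fixes a point of $C$, then so does
$\Gamma$.
\end{lemma}

\begin{proof}
There is a $\Gamma$-invariant set $\{u,u'\}\subset C$ with at most two points. If
$u$ and $u'$ are not antipodal, then their midpoint is fixed. Otherwise
$\{y\in C : d(u,y)=d(u',y)=\pihalf\}$ is a $\Gamma$-invariant closed convex set.
By Lemma~\ref{lem:equator}(i) it has dimension two and is not a subbuilding, so
Theorem~\ref{thm:BL}(iii) applies.
\end{proof}

\section{Unopposed points of root type}\label{sec:roots}

In this section the dimensions of $B$ and $C$ are arbitrary. Let $\Psi$ be a
$W$-invariant simply-laced root system in the model apartment, with roots of
squared length $2$. It need not be the root system of $W$. A
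\emph{$\Psi$-vector} is a vector of $V$ which corresponds to an element of $\Psi$
in some chart, and hence in every chart containing it. The scalar product of two
$\Psi$-vectors lies in $\{0,\pm1,\pm2\}$. If it is $-2$, they are antipodal. If
it is $-1$, their sum is a $\Psi$-vector.

\begin{proposition}\label{prop:roots}
Suppose that the set $R$ of unopposed $\Psi$-vectors of $C$ is non-empty. Then
there is a unique vector $w\in V$ of least norm such that $\ip wr\geq1$ for all
$r\in R$. It lies in $C$, and it is fixed by every element of $\Gamma$ which
preserves the set of $\Psi$-vectors.
\end{proposition}

The direction of $w$ minimizes $\sup_{r\in R}\,(-\cos d(\cdot,r))$. It is thus
the analogue, for the intersection of the balls of radius $\pihalf$ around the
points of $R$, of the weighted incenter of
\cite[Section 2.4.3]{RC:subcomplexes}. The difficulty is to show that this
function takes a negative value.

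\begin{proof}
For non-empty $P\subset R$, consider the closed convex set
\[
D(P)=\{x\in V : \ip xr\geq1\text{ for all } r\in P\}.
\]
Call $P$ \emph{admissible} if $D(P)\neq\emptyset$. In this case $D(P)$ has a
unique element $w(P)$ of least norm. Sets with one element are admissible.

The norm $|w(P)|$ takes only finitely many values. Indeed, let $\sigma$ be a
chamber containing $w(P)$. Then $w(P)$ has least norm in $D(P)\cap\sigma$. By
\eqref{eq:retraction}, this polyhedron is defined in the model chamber by a
subset of the finite set $\Psi$.

Choose an admissible $P$ for which $w=w(P)$ has the largest possible norm.
Enlarging $P$ without changing $w$, we may assume that
\[
P=\{r\in R : \ip wr\geq1\}.
\]
We claim that $P=R$. Suppose not. The function $\ip w\cdot$ takes finitely many
values on $R$, so we can choose $c\in R\setminus P$ with $\ip wc$ maximal. Note
that $\ip cr\geq-1$ for all $r\in R$, because $c$ is unopposed.

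\emph{Case $\ip wc\geq0$.} Let $x=w+\frac12c$. By \eqref{eq:concave} we have
$\ip xc\geq1$, and $\ip xr\geq\frac12$ for all $r\in P$. So $P\cup\{c\}$ is
admissible. The vector $w(P\cup\{c\})$ lies in $D(P)$, and it differs from $w$
since $\ip wc<1$. Its norm is therefore larger than $|w|$, a contradiction.

\emph{Case $\ip wc<0$.} Let $A$ be an apartment containing $w$ and $c$. Choose a
chamber $\sigma\subset A$ which contains $w+\varepsilon c$ for all small
$\varepsilon\geq0$, and let $\rho:V\to A$ be the retraction centered at $\sigma$.
For small $\varepsilon>0$ we have $|w+\varepsilon c|<|w|$, so
$w+\varepsilon c\notin D(P)$. By \eqref{eq:retraction} there is $r\in P$ with
\[
\ip wr+\varepsilon\ip c{\rho(r)}<1 .
\]
Only finitely many values of $\ip wr$ occur, and all of them are $\geq1$. Taking
$\varepsilon$ small enough, we conclude that $\ip wr=1$ and $\ip c{\rho(r)}<0$.

The vector $\rho(r)$ is a $\Psi$-vector. Since $\rho$ is $1$-Lipschitz, preserves
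norms and fixes $c$, we obtain
\[
-1\leq\ip cr\leq\ip c{\rho(r)}\leq-1 .
\]
Hence $d(c,r)=d(c,\rho(r))$, and $\rho$ maps the midpoint of $c$ and $r$ to the
midpoint of $c$ and $\rho(r)$. This means that $\rho(c+r)=c+\rho(r)$, and
therefore
\[
\ip w{c+r}=\ip wc+1 .
\]
Now $c+r$ is a $\Psi$-vector in $C$, and it is unopposed by
Lemma~\ref{lem:ideal}. So $c+r\in R$ and $\ip wc<\ip w{c+r}<1$. This contradicts
the choice of $c$.

Thus $P=R$ and $w=w(R)$. By Lemma~\ref{lem:projection}, $p(w)\in D(R)$ and
$|p(w)|\leq|w|$, so $w=p(w)\in C$. An isometry which preserves $C$ and the set of
$\Psi$-vectors preserves $R$, and hence fixes $w$.
\end{proof}

\section{Buildings of dimension three}

We now prove Theorem~\ref{thmi:dim3}. Let $\dim B=3$ and suppose that $C$ is not
a subbuilding. By Theorem~\ref{thm:BL}(ii) and (iii), we may assume that $C$ is
large and top-dimensional. If $B$ is not an irreducible building for its thick
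structure, then all its irreducible factors have dimension at most two. In this
case Proposition~\ref{prop:reduction} and Theorem~\ref{thm:BL}(iii) give a fixed
point.

So let $B$ be thick and irreducible. Its type is $A_4$, $B_4$, $D_4$ or $F_4$,
because no thick building of type $H_4$ exists \cite{Tits:weyl}.

\subsection{Buildings of type $A_4$}

The vertices of $B$ are the proper non-zero subspaces of a five-dimensional
vector space over a skew field \cite{Tits:buildings}. By
Proposition~\ref{prop:triangle} and Lemma~\ref{lem:balanced}, $C$ contains
vertices of three different types. After passing to the dual space if necessary,
we may assume that $C$ contains a one-dimensional subspace.

Let $U$ be the span of all one-dimensional subspaces in $C$, and choose
$\ell_1,\dots,\ell_k$ among them with $U=\ell_1\oplus\dots\oplus\ell_k$. These
vertices lie in a common apartment. In suitable coordinates this apartment is
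$\R^5/\R(1,\dots,1)$, and $\ell_i$ is the class of the standard basis vector
$e_i$. If $k=5$, the $\ell_i$ generate the whole apartment as a cone, and $C$ is
a subbuilding by Theorem~\ref{thm:BL}(i). So $k\leq4$, and $U$ is the vertex
represented by $e_1+\dots+e_k$. Hence $U\in C$.

The type-preserving elements of $\Gamma$ fix $U$, and they form a subgroup of
index at most two. Lemma~\ref{lem:index2} finishes this case.

\subsection{Buildings of types $B_4$, $D_4$ and $F_4$}

We treat these three types together. In the standard coordinates on $\R^4$ we
have $W(D_4)\subset W(B_4)\subset W(F_4)$. All three groups preserve each of the
simply-laced root systems
\[
\Psi_1=\{\pm e_i\pm e_j : i<j\},\qquad
\Psi_2=\{\pm\sqrt2\,e_i\}\cup\bigl\{\tfrac1{\sqrt2}(\pm1,\pm1,\pm1,\pm1)\bigr\}.
\]
An isometry of $B$ is given in charts by elements of the normalizer of the Weyl
group in $O(4)$. For $D_4$ this normalizer is $W(F_4)$, and for $B_4$ it is
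$W(B_4)$. For $F_4$ it is an extension of $W(F_4)$ of degree two which exchanges
$\Psi_1$ and $\Psi_2$. So a subgroup of index at most two in $\Gamma$ preserves
both the set of $\Psi_1$-vectors and the set of $\Psi_2$-vectors. By
Proposition~\ref{prop:roots} and Lemma~\ref{lem:index2}, it suffices to find an
unopposed $\Psi_1$-vector or $\Psi_2$-vector in $C$.

For this purpose we enlarge the Weyl group and regard $B$ as a (possibly
non-thick) building of type $F_4$. The model chamber is then spanned by
\[
\omega_1=(1,1,0,0),\quad \omega_2=(2,1,1,0),\quad
\omega_3=(3,1,1,1),\quad \omega_4=(1,0,0,0).
\]
Here $\omega_1\in\Psi_1$ and $\sqrt2\,\omega_4\in\Psi_2$. By
Proposition~\ref{prop:triangle} there is a balanced face with three vertices. One
of them, say $u$, has the type of $\omega_1$ or of $\omega_4$. If $u$ is
unopposed, we are done.

Otherwise, Proposition~\ref{prop:unopposed}(i) gives a segment of length $\pi$ in
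$C$ which starts at $u$ along an edge and whose interior points are unopposed.
This segment lies in an apartment containing the edge and the other endpoint. In
a suitable chart, $u=\omega_i$ with $i\in\{1,4\}$, and the cone over the interior
of the segment is
\[
\{s\omega_i+t\omega_j : s\in\R,\ t>0\}\qquad\text{for some } j\neq i .
\]
In each of the six cases, this half-plane contains a positive multiple of an
element of $\Psi_1\cup\Psi_2$:
\[
\begin{array}{llll}
i=1: & \quad\omega_4, & \quad\omega_2-\omega_1=(1,0,1,0), &
\quad\omega_3-2\omega_1=(1,-1,1,1);\\[3pt]
i=4: & \quad\omega_1, & \quad\omega_2-2\omega_4=(0,1,1,0), &
\quad\omega_3-2\omega_4=(1,1,1,1).
\end{array}
\]
This completes the proof of Theorem~\ref{thmi:dim3}. \qed

\section{Applications}

\subsection{The Center Conjecture}

\begin{proof}[Proof of Theorem~\ref{thmi:H4}]
A building of type $H_4$ has dimension three, its subcomplexes are closed, and
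its automorphisms are isometries. So Theorem~\ref{thmi:dim3} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:all}]
Let $K$ be a convex subcomplex of $B$ which is not a subbuilding. Decompose $B$
as a join according to the components of its Coxeter diagram. We now use the
given polyhedral structure rather than the thick one. A possible sphere factor on
which $W$ acts trivially lies in every face, hence in $K$. The subcomplex $K$ is
the join of its intersections with the factors. So for some factor $B_1$ with
connected diagram, $K\cap B_1$ is non-empty and not a subbuilding.

The automorphisms preserving $K$ and $B_1$ fix a point $x\in K\cap B_1$. This
follows from Theorem~\ref{thmi:H4} if $B_1$ has type $H_4$, and from the known
cases \cite{BL:centers,MT,LRC,RC:center} otherwise. As in the proof of
Proposition~\ref{prop:reduction}, the sum of the orbit of $x$ is a point of $K$
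fixed by the whole stabilizer of $K$.
\end{proof}

\subsection{Joins of buildings of small dimension}

\begin{proof}[Proof of Theorem~\ref{thmi:factors}]
Suppose that $C$ is not a subbuilding. By Theorem~\ref{thm:BL}(ii) we may assume
that it is large. Let $B_1$ be the factor given by
Proposition~\ref{prop:reduction}. The stabilizer of $B_1$ in $\Gamma$ fixes a
point of $C\cap B_1$, by Theorem~\ref{thmi:dim3} if $\dim B_1=3$ and by
Theorem~\ref{thm:BL}(iii) if $\dim B_1\leq2$. Hence $\Gamma$ fixes a point of
$C$.
\end{proof}

\begin{remark}
Let $G$ be a semisimple algebraic group of relative rank at most four over a
field $k$. Its spherical building has dimension at most three. Choose the metric
to be invariant under the automorphisms in question. Then
Theorems~\ref{thmi:dim3} and~\ref{thm:BL} show that a closed convex set of
directions of real cocharacters of $G$ either contains an opposite of each of its
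points or has a center fixed by its stabilizer. This is the strong Center
Conjecture of \cite{BMR:strong}, in its real form, for these groups.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL:centers}
A.~Balser and A.~Lytchak, \emph{Centers of convex subsets of buildings},
Ann. Global Anal. Geom. \textbf{28} (2005), 201--209.

\bibitem{BL:like}
A.~Balser and A.~Lytchak, \emph{Building-like spaces},
J. Math. Kyoto Univ. \textbf{46} (2006), 789--804.

\bibitem{BMR:strong}
M.~Bate, B.~Martin and G.~R\"ohrle, \emph{The strong Centre Conjecture: an
invariant theory approach}, J. Algebra \textbf{372} (2012), 505--530.

\bibitem{BMR:edifices}
M.~Bate, B.~Martin and G.~R\"ohrle, \emph{Edifices: building-like spaces
associated to linear algebraic groups}, arXiv:2305.11770.

\bibitem{BH}
M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature},
Springer, 1999.

\bibitem{Jacobson}
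N.~Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{KLM}
M.~Kapovich, B.~Leeb and J.~Millson, \emph{Convex functions on symmetric spaces,
side lengths of polygons and the stability inequalities for weighted
configurations at infinity}, J. Differential Geom. \textbf{81} (2009), 297--354.

\bibitem{Kempf}
G.~Kempf, \emph{Instability in invariant theory},
Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{KL:quasi}
B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces
and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997), 115--197.

\bibitem{KL:convex}
B.~Kleiner and B.~Leeb, \emph{Rigidity of invariant convex sets in symmetric
spaces}, Invent. Math. \textbf{163} (2006), 657--676.

\bibitem{LRC}
B.~Leeb and C.~Ramos-Cuevas, \emph{The center conjecture for spherical buildings
of types $F_4$ and $E_6$}, Geom. Funct. Anal. \textbf{21} (2011), 525--559.

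\bibitem{MT}
B.~M\"uhlherr and J.~Tits, \emph{The center conjecture for non-exceptional
buildings}, J. Algebra \textbf{300} (2006), 687--706.

\bibitem{MW}
B.~M\"uhlherr and R.~Weiss, \emph{Receding polar regions of a spherical building
and the center conjecture}, Ann. Inst. Fourier \textbf{63} (2013), 479--513.

\bibitem{RC:center}
C.~Ramos-Cuevas, \emph{The center conjecture for thick spherical buildings},
Geom. Dedicata \textbf{166} (2013), 349--407.

\bibitem{RC:subcomplexes}
C.~Ramos-Cuevas, \emph{Subcomplexes and fixed point sets of isometries of
spherical buildings}, arXiv:1408.3017.

\bibitem{Tits:buildings}
J.~Tits, \emph{Buildings of spherical type and finite BN-pairs},
Lecture Notes in Math. 386, Springer, 1974.

\bibitem{Tits:weyl}
J.~Tits, \emph{Endliche Spiegelungsgruppen, die als Weylgruppen auftreten},
Invent. Math. \textbf{43} (1977), 283--295.

\end{thebibliography}

\end{document}
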